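\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\pr}{\mathbb{R}}
\newcommand{\pz}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\wE}{\widetilde E}

\begin{document}

\title[Singular limits of eigenfunctions]
{Singularity of weak* limits of eigenfunctions on smooth surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth closed surface whose curvature is negative except on one
closed geodesic, and which has a sequence of Laplace eigenfunctions
concentrating entirely on that geodesic. Its geodesic flow is ergodic. We also
show that a negatively curved metric can be changed in a small disc so that all
invariant measures on a given transitive set avoiding the disc project to
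weak* limits of eigenfunctions. Some of these limits are 2-dimensional and
singular.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $S$ be a closed connected orientable surface with a $C^\infty$ metric, area
measure $dA$, geodesic flow $\varphi_t$ and base point map $\Pi:T^1S\to S$. This
note asks how singular the weak* limits of $|\psi|^2dA$ can be, where $\psi$ is
a normalized eigenfunction of the Laplacian with large eigenvalue. Our main
result is:

\begin{theorem}\label{main}
Let $g_0$ be a negatively curved metric on $S$, let $\gamma$ be a simple closed
geodesic and let $U$ be a neighbourhood of $\gamma$. There is a $C^\infty$ metric
$g$, equal to $g_0$ outside $U$, with the following properties.
\begin{enumerate}
\item The curve $\gamma$ is a geodesic of $g$. The curvature of $g$ vanishes on
$\gamma$ and is negative at every other point.
\item The geodesic flow of $g$ is ergodic for the Liouville measure.
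\item The measure $\nu_\gamma$ is a quantum limit of $g$.
\end{enumerate}
\end{theorem}

Here $\nu_\gamma$ denotes normalized arc length on $\gamma$. We call a measure
$\nu$ on $S$ a \emph{quantum limit} if there are eigenvalues $E_k\to\infty$ such
that $|\psi_k|^2dA\to\nu$ weak* for \emph{every} choice of normalized
eigenfunctions $\psi_k$ with eigenvalue $E_k$. Such a limit occurs in every
orthonormal basis of eigenfunctions.

Limits of positive entropy can be produced as well. A compact invariant set
$\Lambda\subset T^1S$ is \emph{transitive} if any two nonempty relatively open
subsets $V,V'$ satisfy $\varphi_t(V)\cap V'\ne\emptyset$ for some $t\ge1$. The
support of an ergodic measure is an example.

\begin{theorem}\label{allmeasures}
Let $g_0$ be a negatively curved metric on $S$, let $\Lambda$ be a transitive set
and let $U$ be a nonempty open set disjoint from $\Pi(\Lambda)$. There is a
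$C^\infty$ metric $g$, equal to $g_0$ outside $U$, such that $\Pi_*m$ is a
quantum limit of $g$ for every invariant probability measure $m$ on $\Lambda$.
\end{theorem}

The Quantum Unique Ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS}
predicts that in negative curvature the normalized area is the only weak* limit;
see \cite{No} for a recent survey. Hovila, J\"arvenp\"a\"a, J\"arvenp\"a\"a and
Ledrappier \cite{HJJL1} singled out a weak form of it, namely that the limits
are not singular. The entropy bounds of \cite{AN,R1} give invariant measures of
dimension at least 2, whereas the projection theorem of \cite{LL} yields absolute
continuity only above dimension 2. The ergodic measures of dimension 2 with
singular projection constructed in \cite{HJJL1} show that these results cannot be
combined to prove the weak form. That construction does not involve
eigenfunctions.

Theorem~\ref{main} shows that the weak form is false as soon as the curvature is
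allowed to vanish along one geodesic. The zero set cannot be made smaller. Indeed,
if the curvature is nonpositive and every geodesic passes through a point of
negative curvature, then the flow is Anosov \cite{E}, and no limit is carried by
a closed geodesic \cite{A,DJN}. Rivi\`ere's entropy bound in nonpositive
curvature \cite{R2} leaves room for limits on flat closed geodesics, and we see
that they occur.

Theorem~\ref{allmeasures} realizes the phenomenon of \cite{HJJL1} by
eigenfunctions. The measures of \cite{HJJL1} have full support, so the theorem does
not apply to them. However, the same authors \cite{HJJL2} found hyperbolic pairs
of pants carrying an ergodic measure whose projection is 2-dimensional and
singular. Doubling such a pair of pants and changing the metric in a small disc
of the second copy, we obtain a smooth surface with a 2-dimensional singular
quantum limit. Every closed geodesic of the first copy also gives a quantum
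limit of this surface.

The closest earlier result is due to Hassell and Hillairet \cite[Appendix]{H}.
For Donnelly's surfaces \cite{D}, which contain a flat cylinder, they showed that
QUE fails for almost every length of the cylinder. Their argument gives positive
mass to the family of closed geodesics in the cylinder. It gives neither full
mass nor a singular part on $S$. For the stadium billiard see \cite{H,LiLiu}, and
for KAM tori see \cite{GH}. Concentration on a closed geodesic was known on the
sphere \cite{JZ} and on surfaces of revolution \cite{CP}. To our knowledge,
Theorem~\ref{main} is the first example with an ergodic geodesic flow.

A closed geodesic is \emph{elliptic} if its linearized Poincar\'e map has
eigenvalues $e^{\pm i\alpha}\ne\pm1$. The proof of Theorem~\ref{allmeasures}
also gives:

\begin{theorem}\label{generic}
In the $C^\infty$ open set of metrics having an elliptic closed geodesic, there
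is a residual set of metrics for which $\nu_\gamma$ is a quantum limit for some
closed geodesic $\gamma$.
\end{theorem}

Contreras and Mazzucchelli \cite{CM} proved that every metric on $S$ is a $C^2$
limit of metrics which are Anosov or have an elliptic closed geodesic. Hence every
metric outside the $C^2$ closure of the Anosov metrics is a $C^2$ limit of metrics
with a singular quantum limit.

We do not settle QUE, or its weak form, in strictly negative curvature. The flow in
Theorem~\ref{main} is not Anosov, and no ergodicity is claimed in
Theorem~\ref{allmeasures}.

The proofs follow Hassell's idea \cite{H} of deforming the metric and comparing the
velocities of eigenvalues. To obtain full concentration on a flat cylinder, we do
not ask for quasimodes with a small error in $L^2$. In Section~\ref{motion} we
show that it is enough for the error to be small in a norm weighted by the
deformation. In Section~\ref{flat} we find such functions by reversing the sign of
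the effective potential, and then shrink the cylinder by a Baire category
argument. Sections~\ref{elliptic} and~\ref{lens} contain the proofs of
Theorems~\ref{generic} and~\ref{allmeasures}.

\section{Motion of eigenvalues}\label{motion}

We first recall a standard fact (see \cite[Chapter 5]{Z}). Any sequence of
normalized eigenfunctions with eigenvalues tending to infinity has a subsequence
along which $|\psi|^2dA\to\Pi_*\mu$, where $\mu$ is an invariant probability
measure on $T^1S$. The same proof applies to eigenfunctions of metrics $g_i$
converging to $g$ in $C^\infty$, and then $\mu$ is invariant under the flow of $g$.
Note also that an invariant measure gives no mass to the vectors which are based
on a geodesic arc and transverse to it, since geodesics in these directions meet
the arc at isolated times.

Let $\mathcal V$ be a weak* open set of probability measures on $S$. We denote by
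$\mathcal O(\mathcal V,k)$ the set of metrics having an eigenvalue larger than $k$
all of whose normalized eigenfunctions satisfy $|\psi|^2dA\in\mathcal V$.

\begin{lemma}\label{open}
The set $\mathcal O(\mathcal V,k)$ is open in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
Let $g_i\to g$ and let $E$ be an eigenvalue of $g$ as in the definition. By the
min-max principle, $g_i$ has an eigenvalue $E_i$ with $E_i\to E$. Any sequence of
normalized eigenfunctions for the $E_i$ is bounded in $H^1$. Hence it has a
subsequence converging in $L^2$ to a normalized eigenfunction for $E$. It follows
that $g_i\in\mathcal O(\mathcal V,k)$ for large $i$.
\end{proof}

For the rest of this section fix a metric $g$. The symbols $\Delta$, $dA$,
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $g$. Let $\chi\ge0$ be a
smooth function, not identically zero, and put
\[
g_t=(1+t\chi)g,\qquad 0\le t\le1.
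\]
Since $S$ has dimension two, the eigenvalue equation of $g_t$ reads
\begin{equation}\label{pencil}
-\Delta u=E(1+t\chi)u.
\end{equation}
We apply Rellich's theorem \cite[Theorem VII.3.9]{K} to the operators
$(1+t\chi)^{-1/2}\Delta(1+t\chi)^{-1/2}$. It arranges the eigenvalues and an
orthonormal eigenbasis of $L^2(S,g_t)$ into real analytic branches $E_j(t)$ and
$u_j(t)$, $j\ge0$, with $E_0=0$. Set
\[
\beta_j(t)=\int_S\chi|u_j(t)|^2\,dA.
\]
Then $0<\beta_j\le\max\chi$, the strict inequality being unique continuation.
Differentiating \eqref{pencil} and pairing with $u_k$, we get
\begin{equation}\label{velocity}
E_j\langle\chi u_j,u_k\rangle=-E_j'\delta_{jk}
\quad\text{whenever }E_j(t)=E_k(t).
\end{equation}
We shall use three consequences.
\begin{itemize}
\item[(a)] We have $E_j'=-\beta_jE_j$. Thus $E_j$ is strictly decreasing for
$j\ge1$.
\item[(b)] For $E\ge1$, at most $CE$ branches take a value below $E$. This follows
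from $E_j(0)\le e^{\max\chi}E_j(t)$ and Weyl's law for $g$.
\item[(c)] Call $t$ \emph{regular} if any two eigenvalue branches meeting at $t$
are identical. All but countably many $t$ are regular. If $t$ is regular and
$j\ge1$, then every normalized eigenfunction $\psi$ of $g_t$ with eigenvalue
$E_j(t)$ satisfies $\int\chi|\psi|^2dA=\beta_j(t)$.
\end{itemize}

The next lemma is a form of the spectral averaging principle known from random
Schr\"odinger operators \cite{SW}.

\begin{lemma}\label{averaging}
For $h\in L^2(S)$ and every Borel function $F\ge0$ on $(0,\infty)$,
\[
\int_0^1\sum_{j\ge1}F(E_j(t))\,|\langle\sqrt\chi\,h,u_j(t)\rangle|^2\,dt
\le\|h\|^2\int_0^\infty F(E)\,\frac{dE}E.
\]
\end{lemma}

\begin{proof}
Fix $E>0$. For each branch attaining the value $E$, let $t_j$ be the parameter
at which it does so, and put
$e_j=\beta_j(t_j)^{-1/2}\sqrt\chi\,u_j(t_j)$. These functions are orthonormal.
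Indeed, Green's formula and \eqref{pencil} give
\[
E(t_j-t_k)\langle\chi u_j(t_j),u_k(t_k)\rangle=0,
\]
and the case $t_j=t_k$ is covered by \eqref{velocity}. Now substitute $E=E_j(t)$
in the $j$th term. By (a), the left-hand side becomes
$\int F(E)\sum_j|\langle h,e_j\rangle|^2\,dE/E$. The claim follows from Bessel's
inequality.
\end{proof}

\begin{proposition}\label{slow}
Suppose there are numbers $\wE_n\to\infty$, smooth functions $\phi_n$ with
$\|\phi_n\|=1$, and functions $h_n\in L^2(S)$ such that
\begin{equation}\label{weighted}
(-\Delta-\wE_n)\phi_n=(\wE_n\chi)^{1/2}h_n,\qquad \|h_n\|\to0,\qquad
\wE_n\int_S\chi|\phi_n|^2\,dA\to0.
\end{equation}
Then for almost every $t\in[0,1]$ the metric $g_t$ has a sequence of eigenvalues
tending to infinity along which $\int\chi|\psi|^2dA\to0$, uniformly over the
normalized eigenfunctions $\psi$.
\end{proposition}

\begin{proof}
For $\e>0$ let $J$ be the closed set of those $t$ for which $\beta_j(t)\ge\e$ for
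all $j\ge1$. It is enough to prove that $J$ has measure zero. Then almost every
$t$ is regular and has $\inf_j\beta_j(t)=0$. As each $\beta_j(t)$ is positive, the
infimum is approached along eigenvalues tending to infinity, and (c) gives the
claim.

Suppose that $|J|>0$. Let $n$ be large, write $E=\wE_n$, and let $0<\delta<1$. By
(a), a given branch is within $\delta$ of $E$ for a set of $t\in J$ of measure at
most $4\delta/(\e E)$. Let $J'$ consist of those $t\in J$ for which no eigenvalue
is within $\delta$ of $E$. By (b), $|J'|\ge|J|-C\delta/\e$. (This is Wegner's
estimate \cite{W}.) Fix $\delta$, independently of $n$, so that $|J'|\ge|J|/2$.

Put $h_n^*=(E\chi)^{1/2}\phi_n$, so that $\|h_n^*\|\to0$ and
\[
\bigl(-\Delta-E(1+t\chi)\bigr)\phi_n=(E\chi)^{1/2}(h_n-th_n^*).
\]
Pairing with $u_j(t)$ gives
\[
(E_j(t)-E)\,\langle(1+t\chi)\phi_n,u_j(t)\rangle
=E^{1/2}\langle\sqrt\chi\,(h_n-th_n^*),u_j(t)\rangle.
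\]
The norm of $\phi_n$ in $L^2(S,g_t)$ is at least one. Therefore, for $t\in J'$,
Parseval's identity yields
\[
1\le2\Sigma_t(h_n)+2\Sigma_t(h_n^*),\quad\text{where}\quad
\Sigma_t(h)=\sum_{j\ge0}
\frac{E\,|\langle\sqrt\chi\,h,u_j(t)\rangle|^2}{(E_j(t)-E)^2}.
\]
By Parseval's identity again, the terms with $E_j(t)\le E/2$ contribute at most
$4E^{-1}(\max\chi)\|h\|^2$ to $\Sigma_t(h)$. To the other terms we apply
Lemma~\ref{averaging}, taking $F(x)=E(x-E)^{-2}$ if $x>E/2$ and $|x-E|>\delta$,
and $F(x)=0$ otherwise. Their integral over $J'$ is at most $4\|h\|^2/\delta$.
Altogether,
\[
\frac{|J|}2\le8\Bigl(\frac{\max\chi}{E}+\frac1\delta\Bigr)
\bigl(\|h_n\|^2+\|h_n^*\|^2\bigr).
\]
The right-hand side tends to zero as $n\to\infty$, which is a contradiction.
\end{proof}

\section{Concentration on a flat geodesic}\label{flat}

In this section we prove Theorem~\ref{main}. We begin by making $g_0$
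rotationally symmetric near $\gamma$. In Fermi coordinates,
$g_0=dy^2+G_0(y,s)^2ds^2$, where $G_0=1+O(y^2)$, and negative curvature means that
$\partial_y^2G_0>0$. Given $\e>0$, there is a cutoff function $0\le\zeta(y)\le1$
with arbitrarily small support such that $\zeta=1$ near $0$ and
$|y\zeta'|+|y^2\zeta''|\le\e$. For $G=\zeta\cosh y+(1-\zeta)G_0$ we have
\[
\partial_y^2G=\zeta\cosh y+(1-\zeta)\partial_y^2G_0+O(\e),
\]
which is positive if $\e$ is small. Replacing $G_0$ by $G$, we may assume that
$g_0$ is hyperbolic near $\gamma$.

Now $U$ contains a collar $[-3a,3a]\times\pr/2\pi\pz$ with conformal coordinates
$(x,\theta)$ in which $\gamma=\{x=0\}$ and
\[
g_0=e^{f_0(x)}(dx^2+d\theta^2),\qquad f_0\text{ even},\quad f_0''>0.
\]
Let $\mathcal F$ be the set of even convex functions $f\in C^\infty[-3a,3a]$ such
that $f=f_0$ for $|x|\ge2a$ and all derivatives of $f$ of positive order vanish at
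$0$. It is a closed convex subset of $C^\infty[-3a,3a]$, and hence a Baire space.
For $f\in\mathcal F$, let $g_f$ be equal to $e^{f}(dx^2+d\theta^2)$ on the collar
and to $g_0$ elsewhere. The curvature on the collar is $-e^{-f}f''/2$, and
$\gamma$ is a geodesic by symmetry.

\begin{lemma}\label{profiles}
The set $\mathcal P$ of those $f\in\mathcal F$ with $f''(x)>0$ for all $x\ne0$ is
a nonempty dense $G_\delta$ set in $\mathcal F$. Every $f\in\mathcal P$ is the
limit, as $\ell\to0$, of functions in $\mathcal F$ whose second derivative vanishes
exactly on $[-\ell,\ell]$.
\end{lemma}

\begin{proof}
Fix a smooth even function $\omega\ge0$ supported in $a<|x|<2a$ with
$\int_0^{2a}\omega=1$. Let $f=f_0$ or $f\in\mathcal F$, and let $0\le\eta\le1$ be
smooth, even and supported in $(-a,a)$. There is a smooth even function $f^\eta$,
equal to $f_0$ for $|x|\ge2a$, such that
\[
(f^\eta)''=(1-\eta)f''+\Bigl(\int_0^{2a}\eta f''\Bigr)\omega,
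\]
because the integral of the right-hand side over $[0,2a]$ is $f_0'(2a)$.

Take first $f=f_0$, and let $1-\eta$ vanish to infinite order at $0$ and be
positive elsewhere. This gives an element $f_1$ of $\mathcal P$. For
$f\in\mathcal F$ and $0<s\le1$ we have $(1-s)f+sf_1\in\mathcal P$, so $\mathcal P$
is dense. It is clearly a $G_\delta$ set.

Next take $f\in\mathcal P$ and $\eta(x)=\zeta(x/\ell)$, where $\zeta$ is an even
cutoff function equal to $1$ exactly on $[-1,1]$. Since $f''$ vanishes to infinite
order at $0$, we have $f^\eta\to f$ in $C^\infty$ as $\ell\to0$.
\end{proof}

\begin{proposition}\label{cylinder}
Let $0<\ell<a$ and let $f\in\mathcal F$ be such that $f''$ vanishes exactly on
$[-\ell,\ell]$. Then $f$ is a limit of functions $f_t\in\mathcal F$ with the
following property. The metric $g_{f_t}$ has a sequence of eigenvalues tending to
infinity along which the mass of all normalized eigenfunctions outside any
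neighbourhood of the cylinder $\{|x|\le\ell\}$ tends to zero.
\end{proposition}

\begin{proof}
Choose a smooth function $\chi$ on $S$, vanishing on the cylinder and positive
elsewhere, as follows. On the collar it is an even function of $x$, and
\[
\chi=e^{f-f(0)}-1\quad\text{for }|x|\le a.
\]
For $|x|\ge2a$ and outside the collar it is equal to $1$. Put
\[
f_t=f+\log(1+t\chi)-\log(1+t).
\]
For $|x|\le a$ and $0\le t\le1$ the function $1+t\chi=(1-t)+te^{f-f(0)}$ is a sum
of log-convex functions, so $f_t$ is convex there. For $|x|\ge a$ we have $f''>0$.
Hence $f_t\in\mathcal F$ for small $t\ge0$, and $f_t\to f$ as $t\to0$. Moreover,
$g_{f_t}$ is a constant multiple of $(1+t\chi)g_f$. It is therefore enough to
verify the hypothesis of Proposition~\ref{slow} for $g=g_f$.

Write $A=e^{f(0)}$. For $|x|\le a$ we have
$\Delta=A^{-1}(1+\chi)^{-1}(\partial_x^2+\partial_\theta^2)$. Separation of
variables would lead to the repulsive potential $-n^2\chi$. We use the opposite
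sign. Let $v_n$ be the real normalized ground state of
\[
-v_n''+n^2\chi v_n=\mu_nv_n\quad\text{on }(-a,a),\qquad v_n(\pm a)=0.
\]
Let $\mu=(\pi/2\ell)^2$ be the first Dirichlet eigenvalue of $(-\ell,\ell)$. By the
variational principle,
\[
\int(v_n')^2\,dx+n^2\int\chi v_n^2\,dx=\mu_n\le\mu.
\]
Thus $(v_n)$ is bounded in $H^1_0(-a,a)$. Every weak limit has $L^2$ norm one and
vanishes outside $[-\ell,\ell]$, so its Dirichlet integral is at least $\mu$. By
lower semicontinuity, $\liminf\int(v_n')^2dx\ge\mu$, and hence
\begin{equation}\label{potential}
n^2\int\chi v_n^2\,dx\to0.
\end{equation}

Let $\zeta\in C_0^\infty(-a,a)$ be equal to $1$ near $[-\ell,\ell]$, and set
\[
\phi_n=\zeta(x)v_n(x)e^{in\theta},\qquad \wE_n=(n^2+\mu_n)/A.
\]
Then $\|\phi_n\|^2\to2\pi A$, and a direct computation gives
\[
(-\Delta-\wE_n)\phi_n=-\frac{e^{in\theta}}{A(1+\chi)}
\bigl((2n^2+\mu_n)\chi\zeta v_n+2\zeta'v_n'+\zeta''v_n\bigr).
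\]
Divide the right-hand side by $(\wE_n\chi)^{1/2}$. The first term then has norm at
most $Cn(\int\chi v_n^2dx)^{1/2}$, which tends to zero by \eqref{potential}. The
other two have norm $O(1/n)$, because $\chi$ is bounded below on the support of
$\zeta'$. Finally, $\wE_n\int\chi|\phi_n|^2dA\to0$ by \eqref{potential}. After
normalizing $\phi_n$ we obtain \eqref{weighted}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $k>1/a$, let $\mathcal V_k$ be the open set of probability measures giving mass
more than $1-1/k$ to $\{|x|<1/k\}$. By Lemma~\ref{open}, the set of
$f\in\mathcal F$ with $g_f\in\mathcal O(\mathcal V_k,k)$ is open. It is dense by
Lemma~\ref{profiles} and Proposition~\ref{cylinder}, applied with $\ell<1/k$. By
Baire's theorem there is $f\in\mathcal P$ such that $g=g_f$ belongs to
$\mathcal O(\mathcal V_k,k)$ for all these $k$.

Property (1) holds because $f\in\mathcal P$. On a closed nonpositively curved
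surface of genus at least two, the geodesic flow is ergodic on the set of geodesics
that pass through a point of negative curvature \cite{P,BB}. Here the complement of
this set consists of the two orientations of $\gamma$, which gives (2).

For (3), choose eigenvalues $E_k>k$ as in the definition of
$\mathcal O(\mathcal V_k,k)$, and any normalized eigenfunctions $\psi_k$. Each
limit point of $|\psi_k|^2dA$ is carried by $\gamma$ and is the projection of an
invariant measure. The latter gives no mass to vectors transverse to $\gamma$, so
it is carried by the two closed orbits over $\gamma$. Its projection is therefore
$\nu_\gamma$.
\end{proof}

\section{Concentration on elliptic geodesics}\label{elliptic}

Closed geodesics are now assumed to be primitive, but they may have
self-intersections. An elliptic closed geodesic is \emph{irrationally elliptic} if
$\alpha/\pi$ is irrational. We need the Gaussian beams of Ralston \cite{Ra} and
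Colin de Verdi\`ere \cite{CdV}. We recall their construction in order to see how it
depends on a parameter.

\begin{lemma}\label{beams}
Let $g_t$, $0\le t\le1$, be a smooth family of metrics for which $\gamma$ is a
closed geodesic of length $L(t)$, irrationally elliptic at $t=0$. There are
$\tau,C>0$ and smooth real functions $c_0,\dots,c_3$ on $[0,\tau]$ such that, for
all large $n$ and all $t\in[0,\tau]$, the number
\[
\wE_n(t)=\kappa^2+\sum_{i=0}^3c_i(t)\kappa^{1-i/2},\qquad
\kappa=\frac{2\pi n}{L(t)},
\]
is within $C/n$ of an eigenvalue of $g_t$.
\end{lemma}

\begin{proof}
Use Fermi coordinates $(r,y)$ for $g_t$, with $r\in\pr/L\pz$, on an annulus
immersed in $S$. Put $y=\kappa^{-1/2}Y$ and $\phi=e^{i\kappa r}w(r,Y)$. Taylor
expansion of the metric in $y$ gives
\begin{gather*}
(-\Delta_{g_t}-\kappa^2)\phi
=\kappa e^{i\kappa r}(P_0+\kappa^{-1/2}P_1+\kappa^{-1}P_2+\cdots)w,\\
P_0=-2i\partial_r-\partial_Y^2+K(r)Y^2.
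\end{gather*}
Here $K$ is the curvature along $\gamma$, and the $P_i$ are differential operators
whose coefficients are smooth in $(t,r)$ and polynomial in $Y$.

By ellipticity, there is a complex Jacobi field $Z$ with $\operatorname{Im}(Z'/Z)>0$
and $Z(r+L)=e^{i\alpha}Z(r)$, where $\alpha$ is the increment of $\arg Z$. The
Hermite functions built from $Z$ give periodic functions $w_m$, $m\ge0$, with
$P_0w_m=(2m+1)\alpha L^{-1}w_m$. Each $w_m$ is $\exp(iZ'Y^2/2Z)$ times a polynomial
of degree $m$ in $Y$. The operators $P_i$ preserve the space of finite sums
$\sum a_m(r)w_m$ with smooth periodic $a_m$. On this space $P_0-\alpha/L$ acts by
\[
a_m\mapsto-2ia_m'+2m\alpha L^{-1}a_m.
\]
This map is invertible if $m\alpha\notin2\pi\pz$. For $m=0$ its range consists of
the functions of mean zero.

Starting from $w_0$ and $c_0=\alpha/L$, we can therefore determine three correction
terms of $w$ and the constants $c_1,c_2,c_3$ so that
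$\|(-\Delta_{g_t}-\wE_n(t))\phi\|\le C\kappa^{-1}\|\phi\|$, after cutting $\phi$
off in $y$. Only finitely many $m$ are involved. Hence the construction is smooth
and uniform in $t$ on some interval $[0,\tau]$. Since the self-intersections of
$\gamma$ are transverse, pushing $\phi$ forward to $S$ changes its norm by a factor
$1+o(1)$. The spectral theorem now gives the claim. The spectrum being real, we may
replace the $c_i$ by their real parts.
\end{proof}

\begin{proposition}\label{fast}
Let $\gamma$ be an irrationally elliptic closed geodesic of $g$ and let $V$ be an
open set meeting $\gamma$. Let $\mathcal V$ be an open neighbourhood of
$\nu_\gamma$ and let $k>0$. Then $g$ is a $C^\infty$ limit of metrics in
$\mathcal O(\mathcal V,k)$ which are equal to $g$ outside $V$.
\end{proposition}

\begin{proof}
Choose a box in $V$, with Fermi coordinates $(r,y)$, which meets $\gamma$ only in
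the arc $\{y=0\}$. For small $d>0$ let $\chi_d=\eta(r)\zeta(y/d)$ be supported in
the box. Here $\eta\ge0$ is not identically zero, and $\zeta\ge0$ is even, equal to
$1$ near $0$ and nonincreasing in $|y|$. Set $v=\int\eta\,d\nu_\gamma>0$.

Fix $d$ and consider $g_t=(1+t\chi_d)g$. The normal derivative of $\chi_d$ vanishes
on $\gamma$, so $\gamma$ is a geodesic of $g_t$. Its length satisfies
$2L'(0)/L(0)=v$. We claim that for all $\e,\tau,E_*>0$ there are a regular
$t\in(0,\tau)$ and an index $j$ such that
\begin{equation}\label{fastbranch}
E_j(t)>E_*\quad\text{and}\quad\beta_j(t)>v-\e.
\end{equation}

Suppose not. By continuity, $\beta_j(t)\le v-\e$ whenever $t\in[0,\tau]$ and
$E_j(t)>E_*$. Decrease $\tau$ so that Lemma~\ref{beams} applies and
$2L'/L\ge v-\e/4$ on $[0,\tau]$. We have $(\log\wE_n)'=-2L'/L+O(1/n)$. Hence, for
large $n$, property (a) gives
\[
\frac d{dt}\log\frac{E_j(t)}{\wE_n(t)}\ge\frac\e2
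\]
on the interval where $E_j>E_*$. Consequently, a given branch is within $C/n$ of
$\wE_n(t)$ for a set of $t$ of measure $O(n^{-3})$. By (b), only $O(n^2)$ branches
come that close. These sets cannot cover $[0,\tau]$ when $n$ is large, contrary to
Lemma~\ref{beams}. This proves the claim.

Now let $d_i\to0$. By \eqref{fastbranch} and (c), there are metrics
$g_i=(1+t_i\chi_{d_i})g$ converging to $g$ in $C^\infty$, and eigenvalues
$E_i\to\infty$ of $g_i$, whose normalized eigenfunctions $\psi_i$ all satisfy
\[
\int\chi_{d_i}|\psi_i|^2\,dA\ge v-1/i.
\]
Let $\Pi_*\mu$ be a limit point of $|\psi_i|^2dA$, with $\mu$ invariant. For fixed
$d$ we have $\chi_d\ge\chi_{d_i}$ when $i$ is large, so
$\int\chi_d\,d\Pi_*\mu\ge v$. Letting $d\to0$ gives
$\int_{\{y=0\}}\eta\,d\Pi_*\mu\ge v$. Transverse vectors contribute nothing to this
integral. By invariance, it therefore equals $v$ times the mass of the two closed
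orbits over $\gamma$. This mass must be one, and $\Pi_*\mu=\nu_\gamma$. As the
$\psi_i$ were arbitrary, $g_i\in\mathcal O(\mathcal V,k)$ for large $i$.
\end{proof}

We shall use the following elementary perturbation twice. Let $(r,y)$ be Fermi
coordinates along an embedded arc with geodesic curvature $q(r)$. Suppose that $q$
and a function $\eta(r)\ge0$ are supported in the interior of the arc. For
$p\in\pr$ and a narrow cutoff function $\zeta$, equal to $1$ near $0$, multiply the
metric by $e^{2u}$, where
\begin{equation}\label{jet}
u=\zeta(y)\bigl(q(r)y-\tfrac12p\,\eta(r)y^2\bigr).
\end{equation}
The arc keeps its arc length parameter. Its new geodesic curvature is
$q-\partial_yu=0$, and the Gaussian curvature along it changes from $K$ to
$K-\Delta u=K+p\eta+q^2$.

\begin{proof}[Proof of Theorem~\ref{generic}]
An elliptic closed geodesic has a continuation $\gamma_g$ for $g$ in an open set of
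metrics, and countably many such sets cover the set under consideration. We work in
one of them.

First, the metrics for which $\gamma_g$ is irrationally elliptic are dense. Apply
\eqref{jet} on a short simple arc of $\gamma_g$, with $q=0$ and $\eta\not\equiv0$.
The derivative at $p=0$ of the trace of the Poincar\'e map is
$-\int\eta(r)Y_r(r+L)\,dr$, where $Y_r$ is the Jacobi field with $Y_r(r)=0$ and
$Y_r'(r)=1$. An elliptic matrix has no real eigenvector, so $Y_r(r+L)$ never
vanishes. Thus the derivative is not zero, and the density follows.

Fix a distance inducing the weak* topology. Consider the metrics having an
eigenvalue larger than $k$ all of whose normalized eigenfunctions have density at
distance less than $1/k$ from $\nu_{\gamma_g}$. They form an open set by the proof
of Lemma~\ref{open}, and a dense set by Proposition~\ref{fast}. The intersection of
these sets over $k\in\mathbb N$ is the required residual set.
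\end{proof}

\section{Elliptic geodesics near invariant measures}\label{lens}

We turn to Theorem~\ref{allmeasures}. The idea is to place in $U$ a lens which
turns a whole unstable family of geodesics into a stable one. Each geodesic of the
family can then be used separately to create an elliptic closed geodesic, by the
mechanism of Newhouse \cite{N}.

The fundamental group has dense orbits on the circle at infinity of the universal
cover. Hence there is a geodesic $\sigma$ of $g_0$ which passes through $U$ and is
asymptotic in both time directions to geodesics of $\Lambda$. It visits a compact
subset of $U$ only during a bounded time. We can therefore find a box
\[
Q=\{|r|\le2r_0,\ |y|\le y_0\}\subset U,
\]
in Fermi coordinates along $\sigma$, which meets $\sigma$ only in the arc
$\{y=0\}$. Let $Q'=Q\cap\{|r|\le r_0\}$. The two rays of $\sigma$ with
$|r|\ge2r_0$, as well as $\Pi(\Lambda)$, are at a positive distance from $Q'$. All
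changes of the metric will take place in $Q'$.

Lift $Q$ to the universal cover. Let $B^-$ and $B^+$ be the Busemann functions of
the backward and forward endpoints of $\sigma$, with signs and constants chosen so
that $B^\pm(r,0)=r$. They are smooth, have unit gradient and satisfy
$B^\pm=r+O(y^2)$. Put
\[
B=(1-\vartheta(r))B^-+\vartheta(r)B^+,
\]
where $\vartheta$ is smooth, $\vartheta=0$ for $r\le-r_0$ and $\vartheta=1$ for
$r\ge r_0$. Then $|\nabla B|=1$ if $y=0$ or $|r|\ge r_0$. For a narrow cutoff
function $0\le\zeta\le1$, equal to $1$ near $0$, the metric
\[
g_1=\bigl(1+\zeta(y)(|\nabla B|^2-1)\bigr)g_0
\]
is smooth and equal to $g_0$ outside $Q'$.

Near $\{y=0\}$ the function $B$ has unit gradient for $g_1$. Its gradient lines are
thus pairwise disjoint geodesic arcs of $g_1$ crossing $Q$. Denote by $\sigma_s$
the one starting at $(-2r_0,s)$. Its continuation is backward and forward
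asymptotic to $\sigma$. For small $s$, the two rays continuing $\sigma_s$ stay
uniformly close to those of $\sigma$, and so keep a positive distance from $Q'$.

\begin{lemma}\label{closing}
Let $s$ be small, let $V$ be a neighbourhood of $\sigma_s$ and let $m$ be an
invariant probability measure on $\Lambda$. There are metrics arbitrarily
$C^\infty$ close to $g_1$, and equal to it outside $V\cap Q'$, which have an
irrationally elliptic closed geodesic $\gamma$ with the following properties: the
set $\gamma\cap Q'$ is a single arc contained in $V$, and $\nu_\gamma$ is as close
to $\Pi_*m$ as we wish.
\end{lemma}

\begin{proof}
Let $v^-$ and $v^+$ be the initial and final tangent vectors of $\sigma_s$.
Approximate $m$ by a finite convex combination of ergodic measures. Form a
pseudo-orbit of the flow of $g_0$ as follows. Follow the forward orbit of $v^+$
until it is very close to $\Lambda$. Then follow very long typical orbit segments
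of these ergodic measures, with durations proportional to their weights. Finish
along the backward orbit of $v^-$, arriving at $v^-$. By transitivity, the pieces
can be joined by orbit segments in $\Lambda$ with arbitrarily small jumps, and the
typical segments can be taken much longer than all the others.

The shadowing lemma for Anosov flows (see \cite{FH}) now gives geodesic arcs
$\Gamma_i$ of $g_0$ with the following properties. They avoid $Q'$, their lengths
tend to infinity, and their normalized length measures converge to $\Pi_*m$. Their
initial vectors converge to $v^+$ and their final vectors converge to $v^-$.

Continue both ends of $\Gamma_i$ across $Q$ as geodesics of $g_1$. Both
continuations converge to $\sigma_s$ in $C^\infty$. Interpolating between them in
$\{|r|\le r_0/2\}$, we close $\Gamma_i$ by an arc converging to $\sigma_s$, whose
geodesic curvature $q_i$ tends to zero in $C^\infty$. Apply \eqref{jet} along this
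arc, with fixed $\zeta$ and fixed $\eta\not\equiv0$ chosen so that $u$ is supported
in $V\cap Q'$. The closed curve $\gamma_i$ becomes a geodesic for every $p$. The
new metric tends to $g_1$ as $i\to\infty$ and $p\to0$, and
$\nu_{\gamma_i}\to\Pi_*m$.

It remains to choose $p$. Write Jacobi data $(Y,Y')$ in the basis $e^u=(1,U^u)$,
$e^s=(1,U^s)$ of unstable and stable directions of $g_0$, which depends
continuously on the point of $T^1S$. The transfer matrix along $\Gamma_i$ is
diagonal, with entries $\rho_i\to\infty$ and $\rho_i'\to0$. The transfer matrix
along the closing arc converges to that of the equation
\[
Y''+(K+p\eta)Y=0
\]
along $\sigma_s$, where $K$ is the curvature of $g_1$. Let $Y_p$ be the solution with
initial data $e^u$, and let $a(p)$ be the $e^u$-component of its final data. For
fixed $p$, the trace of the Poincar\'e map of $\gamma_i$ is
\[
\rho_i\bigl(a(p)+o(1)\bigr)+o(1)\quad\text{as }i\to\infty.
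\]

The geodesics of the family $(\sigma_s)$ enter along the gradient of $B^-$ and leave
along the gradient of $B^+$. Their normal variation field is therefore unstable at
the entrance and stable at the exit. In other words, the final data of $Y_0$ are a
nonzero multiple of $e^s$. It follows that $a(p)$ is a fixed nonzero multiple of
the final value of the Wronskian $Y_p'Y_0-Y_pY_0'$, which equals
\[
-p\int\eta\,Y_pY_0\,dr.
\]
Hence $a(p_0)$ and $a(-p_0)$ have opposite signs for every small $p_0>0$. For large
$i$, the trace then takes every value in $(-2,2)$ as $p$ runs through
$[-p_0,p_0]$. We choose $p$ so that it equals $2\cos\alpha$ with $\alpha/\pi$
irrational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{allmeasures}]
Choose small numbers $s_k$ decreasing strictly to $0$, and pairwise disjoint
neighbourhoods $V_k$ of the arcs $\sigma_{s_k}$. Choose invariant probability
measures $m_k$ on $\Lambda$ so that every tail of the sequence is dense in the set
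of all such measures. Fix a distance inducing the weak* topology, and let
$\mathcal V_k$ be the open ball of radius $1/k$ about $\Pi_*m_k$.

Starting from $g_1$, we change the metric successively in the sets $V_k\cap Q'$. At
step $k$, Lemma~\ref{closing} gives an irrationally elliptic closed geodesic
$\gamma$ with $\nu_\gamma\in\mathcal V_k$. The earlier changes do not interfere,
because $\gamma$ meets $Q'$ only in $V_k$. By Proposition~\ref{fast}, a further
change in $V_k\cap Q'$ puts the metric in $\mathcal O(\mathcal V_k,k)$.

Both changes can be made arbitrarily small in $C^\infty$, and the sets
$\mathcal O(\mathcal V_k,k)$ are open by Lemma~\ref{open}. We may thus arrange that
the metrics converge in $C^\infty$ to a metric $g$ lying in all of these sets. This
metric equals $g_0$ outside $U$. Given an invariant probability measure $m$ on
$\Lambda$, take a subsequence along which $m_k\to m$. The corresponding eigenvalues
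of $g$ show that $\Pi_*m$ is a quantum limit.
\end{proof}

\end{document}
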